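# A converse to the tree embedding of Wasserstein spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $L^1$ Wasserstein space of an ultrametric space, or of a tree, is isometric to a convex subset of $\ell^1$. By averaging over random trees, one embeds the Wasserstein space of any finite metric space in $L^1$.

We prove a converse that holds for all finite metric spaces. If the Wasserstein space of an $n$-point space embeds in $L^1$ with distortion $D$, then the space embeds in a random dominating tree with expected distortion at most a fixed power of $D\log\log n$. No assumption is made on dimension, symmetry or aspect ratio.

The first step is an entropy argument which turns the embedding into random partitions, with a bound linear in $D$. It shows that when the aspect ratio is polylogarithmic in $n$, random ultrametrics give the best possible embedding up to a factor $O((\log\log n)^3)$.

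## 1. Introduction

Given a compact metric space $(X,d)$, let $\mathscr W_p(X)=(\mathscr P(X),\mathrm W_p)$ be its space of probability measures, endowed with the $L^p$ optimal transportation distance. Kloeckner [Klo] proved that when $X$ is ultrametric, $(\mathscr P(X),\mathrm W_p^p)$ is affinely isometric to a convex subset of $\ell^1$, and he suggested that such embeddings are exceptional. We study the converse question: what does an embedding of $\mathscr W_1(X)$ in $L^1$ force on $X$?

From now on $X$ is finite, with $n\geq16$ points. Let $D(X)$ be the infimal bi-Lipschitz distortion of a map from $\mathscr W_1(X)$ to $L^1$, not necessarily affine.

A *dominating tree* is a finite weighted tree $T$ whose vertex set contains $X$ and whose path metric satisfies $d_T\geq d$ on $X$. Let $S(X)$ be the infimum of those $S$ for which some finitely supported random dominating tree satisfies
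$$\mathbb E\,d_T(x,y)\leq S\,d(x,y)\qquad\forall x,y\in X.$$
The Wasserstein space of a tree is isometric to a subset of $\ell^1$. Hence
$$D(X)\leq S(X)=O(\log n),$$
where the first inequality is due to Charikar [Cha] and Indyk–Thaper [IT], and the second to Fakcharoenphol, Rao and Talwar [FRT], improving on Bartal [Bar]. See [Gar] for infinite spaces.

### 1.1. From embeddings to trees

Godard [God] settled the isometric converse: only subsets of trees have a transportation norm that embeds linearly and isometrically in $L^1$. Lower bounds on $D(X)$ are known for specific families, including cubes [KN], grids [NS, GO, GORY] and recursive graphs [BGS, GO].

Gartland, Ostrovskii, Rabani and Young [GORY, §1.2] ask whether any technique can give a distortion of lower order than $S(X)$. Our main result limits the possible gain on every finite metric space.

**Theorem 1.1.** *There is an absolute constant $C$ such that every metric space $X$ with $n\geq16$ points satisfies*
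$$D(X)\leq S(X)\leq\big(2D(X)\log\log n\big)^C.$$

In particular, any family of spaces on which random trees need distortion $(\log n)^{\Omega(1)}$ has Wasserstein spaces that need distortion $(\log n)^{\Omega(1)}$ in $L^1$. The theorem also applies to the other exponents considered in [Klo].

**Corollary 1.2.** *Let $p\geq1$. Suppose that $\Phi:\mathscr P(X)\to L^1$ satisfies*
$$\mathrm W_p^p(\mu,\mu')\leq\|\Phi\mu-\Phi\mu'\|_1\leq D\,\mathrm W_p^p(\mu,\mu')\qquad\forall\mu,\mu'.$$
*Then there is a random tree with $d^p\leq d_T$ and $\mathbb E\,d_T\leq(2D\log\log n)^{O(1)}d^p$.*

There is a linear consequence as well. Let $\mathcal F(X)$ be the transportation cost, or Lipschitz-free, space of $X$. If it is close to a subspace of $L^1$, then it is close to a well complemented one.

**Corollary 1.3.** *The identity of $\mathcal F(X)$ factors as $\mathcal F(X)\xrightarrow{U}\ell^1\xrightarrow{V}\mathcal F(X)$, with $U,V$ linear and $\|U\|\|V\|\leq(2D(X)\log\log n)^{O(1)}$.*

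### 1.2. From embeddings to ultrametrics

At a single scale, the dependence on $D(X)$ is linear.

**Theorem 1.4.** *There is $\beta=O\big(D(X)(\log\log n)^2\big)$ such that for every $r>0$, the space $X$ has a random partition into sets of diameter at most $r$ which separates any two points $x,y$ with probability at most $\beta\,d(x,y)/r$.*

**Corollary 1.5.** *Let $\Delta$ be the ratio of the largest to the smallest positive distance in $X$. There is a random ultrametric $u\geq d$ with*
$$\mathbb E\,u\leq O\big(D(X)(\log\log n)^2\log(2\Delta)\big)\,d.$$

Thus for all graphs of polylogarithmic diameter, averaging the ultrametric coordinates of [Klo] is optimal up to a factor $O((\log\log n)^3)$.

### 1.3. The method

An embedding in $L^1$ is given by a measure on the subsets of $X$, which we call cuts. To prove Theorem 1.4, we reveal random cuts and follow the entropy of a quantization of a hidden point. The argument combines the entropy decrement used in correlation rounding [RT] with a form of Wyner's soft covering [Wyn].

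For Theorem 1.1 we must avoid paying at every scale. We build the tree recursively, and we skip scales along subsets that are bi-Lipschitz to parts of a line. The main steps of the recursion are charged to cuts whose capacity lies in a certain window. A geometric argument shows that a given capacity cannot belong to too many successive windows.

That argument borrows the ball growth of Jerrard [Jer] and Sandier [San], and the extraction of bi-Lipschitz pieces (compare [Jon]). We control cuts of large capacity with random signs, in the spirit of Dor [Dor] and of the mixed Sobolev inequalities of [GO].

### 1.4. Organization of the article

Section 2 contains preliminaries and a reduction. Section 3 proves Theorem 1.4 and Corollary 1.5. Section 4 finds the line-like subsets, and Section 5 builds the tree. Section 6 bounds its cost and proves Theorem 1.1 and its corollaries. Section 7 discusses what remains open.

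## 2. Preliminaries

Balls are closed, and $U^r=\{x:d(x,U)\leq r\}$. A "power of two" may have negative exponent. We set
$$D=2D(X)\geq2,\qquad L=\lceil\log_2\log_2n\rceil\geq2.$$
A positive quantity is *moderate* if it lies between $(DL)^{-C}$ and $(DL)^C$ for an absolute constant $C$.

### 2.1. Wasserstein spaces and cuts

The space $\mathcal F(X)$ consists of the signed measures $\sigma$ of total mass zero, with the norm $\|\sigma\|=\max\int f\,d\sigma$ over $1$-Lipschitz functions $f$. By Kantorovich duality, $\mathrm W_1(\mu,\mu')=\|\mu-\mu'\|$.

We use the linearization theorem of Naor and Schechtman ([NS, Lemma 3.1]; see [GO] for arbitrary finite spaces): *$D(X)$ is the infimal distortion of a linear map from $\mathcal F(X)$ to a finite-dimensional $\ell^1$ space.* So there are finitely many functions $f_i$ with
$$\|\sigma\|\leq\sum_i\Big|\int f_i\,d\sigma\Big|\leq D\|\sigma\|.$$

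A *cut* is a nonempty proper subset $A\subset X$. Its weight $m(A)$ is the sum over $i$ of the lengths of the sets $\{t:\{f_i>t\}=A\}$. Then
$$\|\sigma\|\leq\sum_Am(A)|\sigma(A)|\leq D\|\sigma\|.\tag{1}$$
The first inequality follows from the layer cake formula. The second holds for $\sigma=\delta_x-\delta_y$, hence for all $\sigma$ by convexity.

For a family $\mathcal A$ of cuts, let $\rho_{\mathcal A}(x,y)$ be the total weight of those that contain exactly one of $x,y$. By (1), $\rho_{\mathcal A}\leq Dd$.

### 2.2. Random partitions

A family of disjoint sets *separates* two points if one of the sets contains exactly one of them. We recall the construction of Calinescu, Karloff and Rabani [CKR].

**Lemma 2.1.** *Let $f_1,\dots,f_N$ take values in $[0,\infty]$. Choose $u$ uniformly in $(0,1)$, order the sets $\{f_i<u\}$ uniformly at random, and remove from each set those that precede it. If $f_i(x)\leq f_i(y)+\ell$ and $f_i(y)\leq f_i(x)+\ell$ for all $i$, then $x,y$ are separated with probability at most $(1+\log N)\ell$.*

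*Proof.* Number the functions by increasing $\min(f_i(x),f_i(y))$. If $x,y$ are separated, then the first set to meet $\{x,y\}$ contains only one of them. For this set to have index $k$, the number $u$ must lie in an interval of length at most $\ell$, and $k$ must precede $1,\dots,k-1$. This has probability at most $\ell/k$. ∎

### 2.3. Irreducible graphs

A *graph* on $X'\subset X$ gives a weight $c(e)\geq0$ to each pair, or edge, $e=\{x,y\}$ of $X'$. The *volume* of $e$ is $\nu(e)=c(e)d(e)$. For a set $U$ of points, put
$$\nu(U)=\sum_{e\subset U}\nu(e),\qquad\partial(U)=\sum_{|e\cap U|=1}c(e).$$
A set $X_0\subset X'$ with at least two points is *irreducible* if
$$\nu(X_0)\geq2\operatorname{diam}(X_0)\,\partial(X_0)\quad\text{and}\quad\nu(U)\leq2\operatorname{diam}(U)\,\partial(U)\ \text{ for all }U\subsetneq X_0.\tag{2}$$
Sections 4 to 6 prove the following statement.

**Proposition 2.2.** *There is a moderate $F$ such that every irreducible set $X_0$ has a dominating tree $T_0$ of diameter at most $F\operatorname{diam}X_0$ with*
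$$\sum_{e\subset X_0}c(e)d_{T_0}(e)\leq F\nu(X_0).$$

**Lemma 2.3.** *Proposition 2.2 implies $S(X)\leq3F$.*

*Proof.* We show by induction on $|X'|$ that every graph has a dominating tree of cost $\sum c(e)d_T(e)\leq3F\nu(X')$.

Assume $|X'|\geq2$. Take a minimal set $X_0$ with at least two points that satisfies the first inequality in (2); the set $X'$ itself satisfies it. Then $X_0$ is irreducible.

Contract $X_0$ to one of its points $o$, redirecting to $o$ the edges that leave $X_0$. The new graph has volume at most
$$\nu(X')-\nu(X_0)+\operatorname{diam}(X_0)\partial(X_0)\leq\nu(X')-\tfrac12\nu(X_0).$$
Glue its tree to $T_0$ at $o$. The result dominates $d$ by the triangle inequality. Its cost is at most
$$3F\big(\nu(X')-\tfrac12\nu(X_0)\big)+F\nu(X_0)+F\operatorname{diam}(X_0)\partial(X_0)\leq3F\nu(X').$$

Now consider the convex set of functions on pairs that are bounded below by $\mathbb E\,d_T$ for some random dominating tree. If it did not contain $F'd$ for some $F'>3F$, separation would give a nonzero $c\geq0$ with $\sum c\,d_T\geq F'\sum c\,d$ for every dominating tree. This contradicts the bound just proved. ∎

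## 3. From cuts to partitions

### 3.1. An entropy inequality

Let $Z\subset X$ have diameter at most $R$. A family $\mathcal A$ of cuts is *$\delta$-faithful* on $(Z,R)$ if
$$\mathrm W_1(\mu,\mu')\leq\sum_{A\in\mathcal A}m(A)|\mu(A)-\mu'(A)|+\delta R\qquad\forall\mu,\mu'\in\mathscr P(Z).\tag{3}$$
By (1), the family of all cuts is $0$-faithful.

Fix a $\delta$-faithful family $\mathcal A$. Reveal each $A\in\mathcal A$ at an independent exponential time of rate $m(A)/R$. Let $\Pi_t$ be the partition of $X$ generated by the cuts revealed by time $t$; we call its members *atoms*. Then
$$\mathbb P(\Pi_t\text{ separates }x,y)\leq t\,\rho_{\mathcal A}(x,y)/R.\tag{4}$$
Fix $\pi\in\mathscr P(Z)$, and consider the relative quantization error with $M$ centers per atom:
$$\mathcal E(t,M)=\frac1R\,\mathbb E\sum_{G\in\Pi_t}\ \min_{O\subset Z,\ 1\leq|O|\leq M}\int_Gd(x,O)\,\pi(dx).$$
It is non-increasing in both variables, and vanishes when $M\geq n$.

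**Lemma 3.1.** *For $t\geq0$, $s>0$ and integers $M\geq1$, $M'\geq256$,*
$$\mathcal E(t+s,M')\leq\mathcal E(t,M)+\delta+\frac D{M'^{1/4}}+\frac{8\log M}{s\log M'},$$
$$\mathcal E(t+s,1)\leq\mathcal E(t,M)+\delta+\sqrt{\frac{2D\log M}s}.$$

*Proof.* Rescale $d$ and $m$ so that $R=1$. Replacing cuts by their complements, we may assume that they all avoid a fixed point of $Z$. Then
$$\sum_{A\in\mathcal A}m(A)\mu(A)\leq D\qquad\forall\mu\in\mathscr P(Z).\tag{5}$$

Let $x$ have law $\pi$, independently of the cuts. Let $z$ be its nearest center in an optimal set of at most $M$ centers for its atom at time $t$. Thus $\mathbb E\,d(x,z)=\mathcal E(t,M)$.

For $t'\geq t$, let $\mathcal G_{t'}$ record the cuts revealed by time $t'$, their times, and the atom of $x$ in $\Pi_{t'}$. The conditional entropy $H(z\mid\mathcal G_{t'})$ lies in $[0,\log M]$. Let $I_A$ be the mutual information of $z$ and $\mathbf 1_A(x)$ under the conditional law given $\mathcal G_{t'}$. Revealing $A$ lowers the conditional entropy by $I_A$ on average, so
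$$-\frac d{dt'}H(z\mid\mathcal G_{t'})=\mathbb E\sum_Am(A)I_A.$$
We can therefore fix $t'\in[t,t+s]$ with
$$\mathbb E\sum_Am(A)I_A\leq\frac{\log M}s.\tag{6}$$

Condition on $\mathcal G_{t'}$. Let $\mu$ be the law of $x$, and $\mu_z$ its law given $z$. Draw independent copies $z_1,\dots,z_k$ of $z$, and set
$$O=\{z_1,\dots,z_k\},\qquad\mu'=\frac1k\sum_i\mu_{z_i}.$$
Since $d(\cdot,O)$ is $1$-Lipschitz,
$$\int d(\cdot,O)\,d\mu\leq\frac1k\sum_i\int d(\cdot,z_i)\,d\mu_{z_i}+\mathrm W_1(\mu,\mu').$$
Taking expectations gives
$$\mathcal E(t+s,k)\leq\mathcal E(t',k)\leq\mathcal E(t,M)+\mathbb E\,\mathrm W_1(\mu,\mu').$$

We estimate the last term with (3), still conditioning on $\mathcal G_{t'}$. For a cut with $\mu(A)>0$, put $\xi=\mu_z(A)/\mu(A)$, which has mean $1$. With $\phi(\xi)=\xi\log\xi-\xi+1\geq0$, we have
$$\mu(A)\,\mathbb E\phi(\xi)\leq I_A,$$
because $I_A$ is the sum of this term and the corresponding term for $X\setminus A$.

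For $k=M'$, split $\xi$ according to whether it exceeds $\sqrt{M'}$. The lower part has second moment at most $\sqrt{M'}$. On the upper part, $\phi(\xi)\geq\frac14\xi\log M'$. Hence
$$\mathbb E|\mu'(A)-\mu(A)|\leq\frac{\mu(A)}{M'^{1/4}}+\frac{8I_A}{\log M'}.$$
Summing with (5) and (6) gives the first inequality.

For $k=1$, Pinsker's inequality gives $\mathbb E|\mu'(A)-\mu(A)|\leq\sqrt{2\mu(A)I_A}$. The second inequality follows from Cauchy–Schwarz, (5) and (6). ∎

**Proposition 3.2.** *Let $0<\alpha<1$ and $\delta\leq\alpha/L$.*

1. *There is $M\leq(D/\alpha)^8$ with $\mathcal E(16L^2/\alpha,M)\leq4\alpha$.*
2. *We have $\mathcal E(\tau,1)\leq6\alpha$ for $\tau=16L^2/\alpha+16D\alpha^{-2}\log(D/\alpha)$.*

*Proof.* Put $M_j=2^{2^j}$, so that $\mathcal E(0,M_L)=0$. Let $j_0$ be the least $j\geq3$ with $DM_j^{-1/4}\leq\alpha$, and let $M=M_{j_0}$. Then $M\leq(D/\alpha)^8$.

Pass from $M_{j+1}$ to $M_j$ for $j=L-1,\dots,j_0$, using Lemma 3.1 with $s=16L/\alpha$. The total error is at most
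$$L\delta+\sum_{j\geq j_0}DM_j^{-1/4}+16L/s\leq4\alpha.$$
This proves (1). The second inequality of Lemma 3.1 then gives (2). ∎

### 3.2. Proof of Theorem 1.4 and Corollary 1.5

Let $Z$ have diameter at most $R$ and let $\pi\in\mathscr P(Z)$. Apply Proposition 3.2 (1) with all cuts and $\alpha=1/64$. In each atom, apply Lemma 2.1 to the functions $(8d(\cdot,o)/R-1)_+$, where $o$ runs over its centers.

This gives a random family of disjoint subsets of $Z$, each of diameter at most $R/2$. By Markov's inequality, it covers $\pi$-mass at least $1/2$ on average. By (4), it separates $x,y$ with probability at most $\beta_0d(x,y)/R$, where $\beta_0=O(DL^2)$.

The laws of families with this diameter bound and this separation bound form a compact convex set. By the minimax theorem, one of them covers *each* point with probability at least $1/2$. Draw independent copies of it, and assign each point to the first set that contains it. Two points are separated only if the first copy that covers either of them separates them. This has probability at most $2\beta_0d(x,y)/R$.

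Apply this construction recursively at the scales $R=2^jr$, starting above $\operatorname{diam}X$ and ending at $2r$. Summing the geometric series proves Theorem 1.4. We fix such a $\beta\geq1$ for the rest of the article.

For Corollary 1.5, continue the recursion until all sets are points. Let $u(x,y)$ be the scale $R$ at which $x,y$ are separated. This is an ultrametric dominating $d$, and each of the $O(\log2\Delta)$ scales contributes at most $2\beta_0d(x,y)$ to its mean. ∎

## 4. Straight parts in irreducible graphs

Fix a graph and an irreducible set $X_0$. From now on, balls and neighborhoods are taken in $X_0$. The quantity $\partial(U)$ still counts all edges leaving $U$, including those that leave $X_0$. For each edge $e\subset X_0$, fix an endpoint $x_e$.

### 4.1. Splitting at a variable scale

The next lemma provides partitions that cut few edges and leave most small balls nearly intact. Fractions with zero denominator are read as zero.

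**Lemma 4.1.** *There is an absolute constant $C_0\geq1$ with the following property. Let $P\subset X_0$, let $h:P\to[0,\infty)$ be $1$-Lipschitz, and let $0<\zeta\leq1$. Then $P$ has a partition, in which the part $P(x)$ containing $x$ has diameter at most $h(x)$, such that*
$$\sum_{\substack{e=\{x,y\}\subset P\\P(x)\neq P(y)}}c(e)\big(h(x)+h(y)\big)\leq C_0\beta\,\nu(P),\tag{7}$$
$$\sum_{e\subset P}\nu(e)\sum_s\frac{\nu(B(x_e,s)\cap P)-\nu(B(x_e,s)\cap P(x_e))}{\nu(B(x_e,s))}\leq C_0\beta\zeta\,\nu(P),\tag{8}$$
*where $s$ runs over the powers of two not exceeding $\zeta h(x_e)$.*

*Proof.* Make each zero of $h$ a singleton. For the other points, put $k(x)=\lfloor\log_2h(x)-a\rfloor$, with $a$ uniform in $[0,1]$. Split each set $\{k=j\}$ by an independent partition from Theorem 1.4 at scale $2^j$.

If $d(x,y)\leq h(x)/2$, then $\mathbb P(k(x)\neq k(y))\leq3d(x,y)/h(x)$. Moreover $h(x)/4<2^{k(x)}\leq h(x)$. So whenever $h(x)>0$,
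$$\mathbb P(P(x)\neq P(y))\leq7\beta\,d(x,y)/h(x).$$
The left sides of (7) and (8) thus have means at most $14\beta\nu(P)$ and $28\beta\zeta\nu(P)$. By Markov's inequality, some outcome satisfies both bounds. ∎

### 4.2. Choice of constants

Set
$$\varepsilon=10^{-4},\qquad\eta=\frac{\varepsilon^2}{100C_0\beta},\qquad\alpha=\frac{\varepsilon\eta}{12},\qquad\delta=\frac\alpha L.$$
Let $\tau$ be the time given by Proposition 3.2 (2) for this $\alpha$, and set
$$\zeta=\frac{\varepsilon\eta}{2D\tau},\qquad K=\frac{192D\tau}\zeta,\qquad Q=200\Big(1+\log\frac{30K}\eta\Big),\qquad q_0=\min\Big(\frac1{400\beta},\frac\eta{48KQ}\Big).$$
All these numbers are moderate. Lemma 4.1 will always be used with this $\zeta$.

### 4.3. Finding a straight part

A nonempty set $Y$ is *straight* if there is a function $u:Y\to\mathbb R$ with
$$d(y,y')/Q\leq|u(y)-u(y')|\leq d(y,y')\qquad\forall y,y'\in Y.$$

Let $P\subsetneq X_0$ have diameter at most $r$, and put $b=\eta r$. Call $P$ *solid at scale $r$* if
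$$\nu(P)>0\quad\text{and}\quad b\,\partial(P)\leq\varepsilon\nu(P).$$
A ball $B(x,s)$ is *heavy* if $x\in P$, $s\leq b/30$, the number $s/3$ is a positive distance in $X$, and
$$\nu(B(x,s))\geq\frac s{Kr}\,\nu(P^r).$$
The condition on $s/3$ only serves to make the family of heavy balls finite.

A set $Y$ *serves* an edge $e\subset P$ if $d(x_e,Y)\leq3s$ for every heavy ball $B(x_e,s)$ that contains $e$.

**Proposition 4.2.** *If $P$ is solid at scale $r$, then some straight set $Y\subset P$ serves edges of total volume at least $q_0\nu(P)$.*

*Proof.* Let $E$ be the set of edges $e\subset P$ contained in no heavy ball centered at $x_e$. These are served by any point. We may therefore assume
$$\nu(E)\leq\nu(P)/(400\beta).\tag{9}$$

The radii of disjoint heavy balls have sum at most $Kr$. Vitali's greedy selection thus gives the following fact.

**(V)** *Every family of heavy balls has a subfamily $B(x_i,s_i)$ with $\sum s_i\leq Kr$, such that each ball of the family is contained in some $B(x_i,3s_i)$.*

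Consider simple paths in $P$ whose endpoints are at distance at least $b$. Let $V$ be the largest total weight of a family of such paths that uses each edge $e$ with weight at most $c(e)$. By linear programming duality, there are lengths $\ell(e)\geq0$ with $\sum c(e)\ell(e)=V$ for which every such path has length at least $1$.

*Step 1: the flow $V$ is large.* Apply (V) to all heavy balls. The tripled balls have radii at most $b/10$, with sum at most $3Kr$. Every edge of $P$ outside $E$ lies in one of them.

We discard some of these balls. As long as there is a remaining center $z$ such that the remaining balls centered in $B(z,b)$ have total radius at least $b/10$, discard those balls and record $z$. We record points $z_1,\dots,z_N$, with $N\leq30K/\eta$. Each discarded ball lies in some $B(z_j,2b)$.

View the remaining balls as balls of $\ell^\infty_n$, in which $X$ embeds isometrically. Whenever two balls meet, replace them by one ball that contains both and whose radius is the sum of their radii. During the time interval $[0,\log2]$, let each radius $s$ grow at speed $s$, and continue merging.

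All radii stay below $b/5$. Indeed, a merger of two such balls has diameter less than $b$. The original balls that constitute it therefore have total radius less than $b/10$, and growth has at most doubled this sum.

Stop at a uniformly random time. Let $\varphi$ send the points of each resulting ball to one original center in that ball, and fix all other points.

While $x$ belongs to a ball of radius $s$ that does not contain $y$, its distance to the complement of that ball is at most $d(x,y)$. This distance grows at speed $s$ and does not decrease at mergers. So the integral of $s$ over these times is at most $d(x,y)$. It follows that
$$d(x,\varphi x)\leq\tfrac25b,\qquad\mathbb E\,d(\varphi x,\varphi y)\leq\Big(1+\frac4{\log2}\Big)d(x,y)\leq7d(x,y).$$

We now partition $P$. First apply Lemma 2.1 to the $\ell$-distances to the sets $P\cap B(z_j,2b)$. This covers those sets by parts of diameter at most $6b$. Partition the rest of $P$ by pulling back under $\varphi$ an independent partition from Theorem 1.4 at scale $b$. These further parts have diameter at most $2b$.

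The second operation separates only edges of $E$. So the total weight $w$ of the separated edges satisfies
$$\mathbb E\,w\leq\frac Q{200}V+\frac{7\beta}b\nu(E).$$
By (2), the unseparated edges have volume at most $12b(\partial(P)+2w)$. Edges outside $E$ are shorter than $b$, so the separated edges have volume at most $bw+\nu(E)$. Consequently
$$\nu(P)\leq12\varepsilon\nu(P)+\frac Q8bV+176\beta\nu(E).$$
Together with (9), this gives
$$bV\geq4\nu(P)/Q.\tag{10}$$

*Step 2: straight subsets of paths.* By (10), the mean $d$-length of a path of the optimal flow is at most $\nu(P)/V\leq Qb/4$. Paths of length at most $Qb/2$ thus carry at least half of the flow. Let $\gamma=(y_0,\dots,y_k)$ be a random such path, chosen proportionally to its weight.

Let $t_i$ be its length up to $y_i$, and set $g_i=d(y_0,y_i)-t_i/Q$. Call $i\geq1$ a *record* if
$$a_i:=g_i-\max_{j<i}g_j>0.$$
The set $Y_\gamma$ of record vertices is straight, with $u=d(y_0,\cdot)$.

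Let $\nu_\gamma$ give mass $a_i$ to the edge $\{y_{i-1},y_i\}$ for each record $i$. Its total mass is at least $g_k\geq b/2$. The mass of each edge is at most its length, so $\bar\nu=\mathbb E\nu_\gamma$ satisfies
$$\bar\nu\leq2\nu/V.\tag{11}$$
Moreover, the edges contained in a ball of radius $t$ have $\nu_\gamma$-mass at most $2t$. Indeed, if $i$ and $j$ are the first and last records among them, this mass is at most $g_j-g_{i-1}\leq2t$.

*Step 3: choosing one path.* Put $p=\eta/(24K)$. Call a heavy ball $B(x,s)$ *avoided* if $Y_\gamma$ meets $B(x,3s)$ with probability at most $p$. By (V), the edges contained in avoided balls have $\bar\nu$-mass at most $6pKr=b/4$. The other edges therefore have $\bar\nu$-mass at least $b/4$.

Each of these other edges $e$ is served by $Y_\gamma$ with probability at least $p$. Indeed, either $e\in E$, or the smallest heavy ball centered at $x_e$ and containing $e$ is not avoided.

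So some $Y_\gamma$ serves edges of $\bar\nu$-mass at least $pb/4$. By (10) and (11), their volume is at least
$$\frac{pbV}8\geq\frac\eta{48KQ}\,\nu(P).\qquad∎$$

## 5. Construction of the tree

### 5.1. Clusters

We define nested sets called *clusters*, starting from $X_0$. Let $S$ be a cluster of diameter $R=R(S)>0$, and let $r=r(S)$ be the largest power of two not exceeding $\zeta R/2$. We split $S$ twice.

1. Apply Lemma 4.1 to $S$ with $h\equiv r$.
2. In each resulting part $P$, choose a straight set $Y_P$. Use Proposition 4.2 if $P$ is solid at scale $r$, and take a single point otherwise. Then apply Lemma 4.1 to $P$ with $h=\eta\,d(\cdot,Y_P)/100$.

The sets so obtained are the children of $S$. Their diameters are at most $\eta r/100\leq R/2$, so the process ends with singletons. Put
$$\Sigma=\sum_{S\text{ cluster}}\nu(S).$$

**Lemma 5.1.** *There is a dominating tree $T_0$ on $X_0$, of diameter at most $8Q\operatorname{diam}X_0$, whose cost is at most a moderate multiple of $\Sigma$.*

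*Proof.* We build a rooted tree for each cluster $S$; for a singleton it is a point. Otherwise, for each part $P$, place the points $y\in Y_P$ at the positions $Qu(y)$ on a segment of length at most $Qr$. Join one end of this segment to a new root by an edge of length $R$.

For each child $S'\subset P$, choose $y'\in Y_P$ nearest to $S'$. Join the root of the tree of $S'$ to the position of $y'$ by an edge of length $\max_{x\in S'}d(x,y')$. This length is at most $2d(x,Y_P)$ for every $x\in S'$. Edges of length zero are contracted.

The tree dominates $d$, by straightness and the triangle inequality. By induction, its depth is at most $R+Qr+2r+4Qr\leq4QR$.

A pair separated by the first splitting of $S$ is at tree distance at most $8QR$. A pair $x,y$ separated by the second splitting is at tree distance at most
$$Qd(x,y)+O(Q/\eta)\big(h(x)+h(y)\big).$$
Since $R/r\leq4/\zeta$, inequality (7) bounds the cost of all these pairs by $O(Q\beta/\zeta)\,\nu(S)$. Sum over $S$. ∎

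### 5.2. Exceptional clusters

For an edge $e$ of a cluster $S$, write $B_e=B(x_e,2r(S))$. A cluster with at least two points is *exceptional* if one of the following holds.

* **(E1)** $\nu(S)\leq\nu(X_0)/n$.
* **(E2)** Its first splitting separates edges of volume at least $\varepsilon\nu(S)/2$.
* **(E3)** $\eta R(S)\partial(S)>\varepsilon\nu(S)$.
* **(E4)** $\displaystyle\sum_{e\subset S}\nu(e)\frac{\nu(B_e)-\nu(B_e\cap S)}{\nu(B_e)}>\varepsilon\nu(S)$.

Otherwise it is *regular*.

**Lemma 5.2.** *The volumes of the exceptional clusters have sum at most $O(\nu(X_0))+\Sigma/5$.*

*Proof.* There are fewer than $n$ clusters with at least two points, so (E1) contributes at most $\nu(X_0)$. Each edge is separated only once, so (E2) contributes at most $2\nu(X_0)/\varepsilon$.

Applying (7) to both splittings gives
$$\sum_{S'\text{ child of }S}R(S')\partial(S')\leq\tfrac12R(S)\partial(S)+2C_0\beta\nu(S).$$
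Summing over $S$ and using (2) for $X_0$, we get
$$\sum_SR(S)\partial(S)\leq\nu(X_0)+4C_0\beta\Sigma.$$
Thus (E3) contributes at most $\nu(X_0)+\Sigma/10$.

For (E4), write $\nu(B_e)-\nu(B_e\cap S)$ as a telescoping sum over the splittings that lead from $X_0$ to $S$. If such a splitting uses the function $h$, then
$$2r(S)\leq\zeta R(S)\leq\zeta h(x_e).$$
Distinct clusters containing $e$ have distinct values of $r(S)$. By (8), the left sides of (E4) therefore have sum at most $2C_0\beta\zeta\Sigma$. So (E4) contributes at most $\Sigma/10$. ∎

## 6. Counting the clusters

### 6.1. Windows of capacities

The *capacity* $\kappa(A)$ of a cut is the total weight $c(e)$ of the edges $e\subset X_0$ that it separates. By (1),
$$\sum_Am(A)\kappa(A)\leq D\nu(X_0).\tag{12}$$

Let $S$ be regular. Let $v$ be the least number such that the edges $e\subset S$ with $\nu(B_e)\leq v$ have volume at least $\varepsilon\nu(S)$.

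Edges longer than $r$ are separated by the first splitting, so their volume is less than $\varepsilon\nu(S)/2$. Every other edge $e$ lies in $B_e$. Hence
$$v\geq\frac{\varepsilon\nu(S)}{2n^2}\geq\frac{\varepsilon\nu(X_0)}{2n^3}.$$

Define two powers of two:

* $\lambda_+(S)$ is the least one that is at least $\nu(S^{2R})/R$;
* $\lambda_-(S)$ is the largest one that is at most $v/(4D\tau R)$.

Then $\lambda_-(S)\leq\lambda_+(S)$. The *window* of $S$ is the set of powers of two in $[\lambda_-(S),\lambda_+(S)]$. By the lower bound on $v$, it has at most
$$J=1+\log_2(32D\tau n^3/\varepsilon)$$
elements. We call a regular cluster a *$\lambda$-cluster* if $\lambda$ belongs to its window.

**Lemma 6.1.** *Let $q=\varepsilon q_0/4$, and let $S$ be a $\lambda$-cluster. The edges of $S$ that lie in at least $j$ strictly smaller $\lambda$-clusters have volume at most $(1-q)^j\nu(S)$.*

*Proof.* Call a part $P$ of the first splitting *light* if it contains an edge with $\nu(B_e)\leq v$. In that case $P^r\subset B_e$, so $\nu(P^r)\leq v$. Since (E2) fails, the light parts have total volume at least $\varepsilon\nu(S)/2$.

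By (7) and the failure of (E3), the parts that are not solid have total volume at most
$$\frac{\eta r}\varepsilon\sum_P\partial(P)\leq\frac{\eta r}\varepsilon\Big(\partial(S)+\frac{C_0\beta\nu(S)}r\Big)\leq\frac\varepsilon4\nu(S).$$
By Proposition 4.2, the edges served by $Y_P$ in light solid parts $P$ therefore have volume at least $q\nu(S)$.

Let $e$ be such an edge, and let $S'\subsetneq S$ be a regular cluster containing it, of diameter $R'$. The second splitting ensures that
$$0<R'\leq\eta\,d(x_e,Y_P)/100.$$
Thus $3R'\leq\eta r/30$ and $9R'<d(x_e,Y_P)$. Since $e$ is served, the ball $B(x_e,3R')$ is not heavy. This ball contains $(S')^{2R'}$, so
$$\lambda_+(S')\leq\frac{2\nu(B(x_e,3R'))}{R'}<\frac{6v}{Kr}\leq\frac v{8D\tau R}<\lambda_-(S).$$
Hence $S'$ is not a $\lambda$-cluster.

The maximal $\lambda$-clusters strictly inside $S$ thus have total volume at most $(1-q)\nu(S)$. The lemma follows by induction on $j$. ∎

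Call a regular cluster $S$ *tame* if the cuts with $\kappa(A)\leq\lambda_+(S)$ are $\delta$-faithful on $(S,R)$, and *wild* otherwise.

### 6.2. Wild clusters

**Lemma 6.2.** *The volumes of the wild clusters have sum at most $2D^2\nu(X_0)/(q\delta^2)$.*

*Proof.* Fix $\lambda$, and consider the wild clusters with $\lambda_+(S)=\lambda$. Going through them by decreasing diameter, select greedily clusters $S_i$, of diameters $R_i$, such that
$$d(S_i,S_j)\geq\max(R_i,R_j)\qquad(i\neq j).$$
Each cluster under consideration lies in some $S_i^{2R_i}$. The maximal ones are disjoint, so their total volume is at most $\lambda\sum R_i$. By Lemma 6.1, the volumes of all of them have sum at most $q^{-1}\lambda\sum R_i$.

Since $S_i$ is wild, there is a difference $\sigma_i$ of two probability measures on $S_i$ with
$$\|\sigma_i\|>\sum_{\kappa(A)\leq\lambda}m(A)|\sigma_i(A)|+\delta R_i.$$
For all signs, $\|\sum\pm\sigma_i\|=\sum\|\sigma_i\|$. Indeed, $\pm\sigma_i$ has a norming function on $S_i$ bounded in absolute value by $R_i/2$, and these functions glue to a $1$-Lipschitz function.

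Apply (1) to this sum and average over independent signs. With $m_\lambda=\sum_{\kappa(A)>\lambda}m(A)$, we obtain
$$\delta\sum_iR_i\leq\sum_{\kappa(A)>\lambda}m(A)\Big(\sum_i\sigma_i(A)^2\Big)^{1/2}\leq\Big(m_\lambda\,D\sum_iR_i\Big)^{1/2}.$$
The last step uses Cauchy–Schwarz, $|\sigma_i(A)|\leq1$, (1) and $\|\sigma_i\|\leq R_i$.

Thus $\sum R_i\leq Dm_\lambda/\delta^2$. Finally, (12) gives $\sum_\lambda\lambda m_\lambda\leq2D\nu(X_0)$, the sum running over powers of two. ∎

### 6.3. Tame clusters

Give the weight $c(e)m(A)$ to each pair $(e,A)$ in which $A$ separates the edge $e\subset X_0$. By (12), the total weight of all pairs is at most $D\nu(X_0)$.

When $\kappa(A)>0$, let $\bar\kappa(A)$ be the least power of two that is at least $\kappa(A)$.

**Lemma 6.3.** *If $S$ is tame, the pairs $(e,A)$ with $e\subset S$ and $\bar\kappa(A)$ in the window of $S$ have total weight at least $3\nu(S)/(4\tau)$.*

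*Proof.* Let $G$ be the set of edges $e\subset S$ with
$$d(e)\leq r\quad\text{and}\quad\nu(B_e\cap S)\geq v/2.$$
The definition of $v$ and the failure of (E2) and (E4) give $\nu(G)\geq(1-4\varepsilon)\nu(S)$.

Let $Z$ be a maximal subset of $\{x_e:e\in G\}$ with mutual distances greater than $4r$. The balls of radius $2r$ around its points are disjoint, so
$$|Z|\leq2\nu(S)/v.$$
For $e\in G$, choose $z_e\in Z$ within distance $4r$ of $x_e$. Let $\pi$ be the law of $z_e$ when $e\in G$ is chosen proportionally to its volume.

Let $\mathcal A$ consist of the cuts with $\kappa(A)\leq\lambda_+(S)$ that separate some pair of points of $Z$. This family is $\delta$-faithful on $(Z,R)$. We first show that
$$w:=\sum_{e\subset S}c(e)\rho_{\mathcal A}(e)\geq\nu(S)/\tau.\tag{13}$$

Take the random partition $\Pi_\tau$ of Proposition 3.2 (2), with one optimal center for each atom. The mean distance from $z_e$ to the center of its atom is at most $6\alpha R=\varepsilon\eta R/2$. By (4), the points $x_e$ and $z_e$ lie in different atoms with probability at most $4rD\tau/R\leq\varepsilon$.

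Call an edge $e\subset S$ *central* if both its ends are within $\eta R$ of the center of the atom of $x_e$. Since $5r\leq\eta R/2$, Markov's inequality shows that the non-central edges have expected volume at most $6\varepsilon\nu(S)$.

Choose an independent radius uniformly in $[\eta R,2\eta R]$. Intersect each atom with $S$ and with the ball of this radius around its center. This gives disjoint sets $U$ of diameter at most $4\eta R$.

By (4), the edges of $S$ separated by $\Pi_\tau$ have expected weight at most $\tau w/R$. Any other edge of $S$ can leave a set $U$ only if it is non-central, and then does so with probability at most $d(e)/(\eta R)$. Therefore
$$\mathbb E\sum_U\partial(U)\leq\partial(S)+\frac{2\tau w}R+\frac{6\varepsilon\nu(S)}{\eta R}.$$
A central edge has length at most $2\eta R$, and lies in some $U$ unless $\Pi_\tau$ separates it. Therefore
$$\mathbb E\sum_U\nu(U)\geq(1-6\varepsilon)\nu(S)-2\eta\tau w.$$
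Irreducibility gives $\nu(U)\leq8\eta R\,\partial(U)$. Since (E3) fails, we conclude that
$$(1-62\varepsilon)\nu(S)\leq18\eta\tau w,$$
which implies (13).

It remains to remove the cuts that lie below the window. We have $\sum_{A\in\mathcal A}m(A)\leq DR|Z|$, as each of these cuts separates a fixed point of $Z$ from another one. The cuts of $\mathcal A$ with $\kappa(A)\leq\lambda_-(S)/2$ thus contribute to $w$ at most
$$\frac{\lambda_-(S)}2\,DR|Z|\leq\frac{\nu(S)}{4\tau}.$$
All other cuts of $\mathcal A$ have $\bar\kappa(A)$ in the window. ∎

**Lemma 6.4.** *The volumes of the tame clusters have sum at most $2\tau MD\,\nu(X_0)$, where $M=\lceil q^{-1}\log(4D\tau J)\rceil$.*

*Proof.* Let $S$ be tame. Discard the edges of $S$ that lie, for some $\lambda$ in its window, in at least $M$ strictly smaller $\lambda$-clusters. By Lemma 6.1, their volume is at most
$$J(1-q)^M\nu(S)\leq\frac{\nu(S)}{4D\tau}.$$
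By (1), the pairs involving these edges have weight at most $\nu(S)/(4\tau)$.

Charge to $S$ the remaining pairs given by Lemma 6.3. Their weight is at least $\nu(S)/(2\tau)$. A pair $(e,A)$ can only be charged to the $M$ smallest $\bar\kappa(A)$-clusters containing $e$. The lemma now follows from (12). ∎

### 6.4. The main theorem and its corollaries

*Proof of Theorem 1.1.* The number $M$ is moderate, because $\log J=O(L+\log(DL))$. Lemmas 5.2, 6.2 and 6.4 give
$$\Sigma\leq\tfrac15\Sigma+(DL)^{O(1)}\nu(X_0).$$
By Lemma 5.1, this proves Proposition 2.2. Lemma 2.3 then gives $S(X)\leq(DL)^{O(1)}$, as required. ∎

*Proof of Corollary 1.2.* The metric $d'(x,y)=\|\Phi\delta_x-\Phi\delta_y\|_1$ satisfies $d^p\leq d'\leq Dd^p$, where $D$ is now the constant in the statement. Its $L^1$ Wasserstein distance lies between $\mathrm W_p^p$ and $D\,\mathrm W_p^p$. So $\Phi$ embeds $\mathscr W_1(X,d')$ with distortion at most $D^2$. Apply Theorem 1.1 to $(X,d')$. ∎

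*Proof of Corollary 1.3.* By Gupta's theorem [Gup], the metric that a tree induces on a subset is within distortion $8$ of the metric of a tree on exactly that subset. Hence there are dominating trees $T$ with vertex set $X$, and probabilities $p_T$, such that $\sum p_Td_T\leq16S(X)d$.

Each $\mathcal F(X,d_T)$ is isometric to $\ell^1_{n-1}$. On the $\ell^1$-sum of these spaces, take
$$U\sigma=(p_T\sigma)_T,\qquad V(\sigma_T)_T=\sum_T\sigma_T.$$
Then $VU$ is the identity, $\|U\|\leq16S(X)$ and $\|V\|\leq1$. ∎

## 7. Concluding remarks

Trees cannot be replaced by ultrametrics in Theorem 1.1. A path with $n$ vertices has $D(X)=1$, while dominating ultrametrics need expected distortion of order $\log n$ [Bar]. This also shows that the factor $\log\Delta$ in Corollary 1.5 cannot be dropped.

We have not optimized the exponent $C$, and we do not know whether the factor $\log\log n$ is necessary. It enters twice: in the successive halvings of entropy in Proposition 3.2, and in the union bound over a window in Lemma 6.4. Removing it would show that for any compact metric space whose Wasserstein space embeds in $L^1$, the finite subsets embed in random trees with uniformly bounded distortion. That statement is not proved here.
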